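\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\overline{\F}}\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathcal{U}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rhob}{\bar\rho}\newcommand{\rb}{\bar r}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{On the parity condition in Serre's conjecture for\\
2-dimensional mod $p$ representations of $\mathrm{Gal}(\Qb/\Q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
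\maketitle

\begin{abstract}
Fix a level $N$ and a weight $k\geq 2$. We prove that, taking all primes $p$
together, there are only finitely many even irreducible representations
$\mathrm{Gal}(\Qb/\Q)\to\GL_2(\Fb_p)$ of level $N$ and Serre weight $k$.
Thus for large $p$ Serre's conjecture holds without its oddness hypothesis.
Calegari and Venkatesh had deduced this from conjectural generalisations of
Serre's conjecture.

The proof goes through a finiteness theorem for 3-dimensional conjugate
self-dual compatible systems over $\Q(i)$. We obtain it by killing
ramification one prime at a time, as Khare and Wintenberger do, but the
property carried through the induction is finiteness rather than modularity.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\rhob:G_\Q\to\GL_2(\Fb_p)$ be continuous and irreducible. Serre \cite{S}
defines its level $N(\rhob)$ and its weight $k(\rhob)\ge2$ by local recipes,
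which make no reference to complex conjugation $c$. We call $\rhob$
\emph{even} if $p>2$ and $\rhob(c)$ is scalar, and \emph{odd} otherwise. Odd
representations arise from newforms of the predicted level and weight. This is
Serre's conjecture, proved in \cite{KW2}, \cite{Ki2} by the method introduced
in \cite{KW1}. This paper is about the even ones.

\begin{theorem}\label{main}
Let $N\geq1$ and $k\geq2$. There are only finitely many pairs $(p,\rhob)$, with
$p$ a prime and $\rhob:G_\Q\to\GL_2(\Fb_p)$ an even irreducible representation
up to isomorphism, such that $N(\rhob)\mid N$ and $k(\rhob)=k$.
\end{theorem}

Together with Serre's conjecture this gives:

\begin{cor}
There is a constant $p_0(N,k)$ such that, for $p>p_0(N,k)$, every irreducible
$\rhob:G_\Q\to\GL_2(\Fb_p)$ with $N(\rhob)\mid N$ and $k(\rhob)=k$ arises from
an eigenform in $S_k(\Gamma_1(N))$.
\end{cor}

On the way we prove two other finiteness statements.
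\begin{enumerate}
\item There are finitely many potentially automorphic, strongly irreducible,
conjugate self-dual compatible systems of dimension 3 over $\Q(i)$ with bounded
ramification and bounded regular weights (Theorem \ref{fin}). Nothing is
assumed about their fields of coefficients.
\item For fixed $p$ there are finitely many semisimple 2-dimensional mod $p$
representations of $G_\Q$ of given level, of either parity (Proposition
\ref{fixedp}).
\end{enumerate}

Theorem \ref{main} was predicted by Calegari and Venkatesh, who derive it from
conjectural generalisations of Serre's conjecture in the section on even
representations of \cite{CV}. It is a mod $p$ counterpart of Calegari's
theorems \cite{C} on the non-existence of even $p$-adic representations with
distinct Hodge--Tate weights. Statement 2 is a case of a conjecture of Khare
\cite{Kh} and Moon \cite{Mo}; see \cite{LX} for a recent account. The earlier
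unconditional results on even $\rhob$ that we know of rest on discriminant
bounds for the field cut out by $\rhob$ (see \cite{MT}), and so concern small
$p$.

\medskip
The proof has the following ingredients.

-- An even $\rhob$ is not expected to have any geometric lift of weight $k$.
But, as in \cite{C}, the restriction of $\ad^0\rhob$ to an imaginary quadratic
field has the right sign for a unitary group in 3 variables. We lift it to a
compatible system by the method of \cite{KW1}, in the form given to it in
\cite{BLGGT} and \cite{BG}. We need such lifts in every odd characteristic,
including 3, which divides the dimension. For this we run Harris's tensor
product trick \cite{H} with a non-normal extension.

-- We kill ramification as in Section 5.2 of \cite{KW1}. To carry automorphy
through this induction one would need lifting theorems with no hypothesis on
the residual image. To carry finiteness it is enough that members of compatible
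systems be isolated among geometric representations. This follows from a
theorem of Newton and Thorne \cite{NT}.

-- The induction starts from a discriminant bound for 3-dimensional mod 2
representations of $G_{\Q(i)}$, in the spirit of Tate \cite{Tate} and Moon
\cite{Mo}.

-- Infinitely many even $\rhob$ would then come from a single compatible
system. This system would descend to $\Q$ and be even, contradicting a theorem
of Taylor \cite{Tay}.

\medskip
The constant $p_0(N,k)$ that we obtain is not effective, and we do not prove
that our compatible systems are automorphic over $\Q(i)$ itself.

\medskip\noindent{\bf Notation.} Throughout, $K=\Q(i)$ and $\delta$ is its
quadratic character. Representations are continuous. The cyclotomic character
is $\epsilon$; it has Hodge--Tate weight 1 and reduction $\omega$. A
representation is \emph{strongly irreducible} if it is irreducible on every
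open subgroup. A representation $r$ of $G_K$ is \emph{conjugate self-dual} if
$r^c\cong r^\vee$.

Let $\U=\GL_3\rtimes\{1,j\}$ with $jgj={}^tg^{-1}$. Homomorphisms to $\U$ from
$G_\Q$ or its decomposition groups are always assumed to induce $\delta$ on the
quotient $\{1,j\}$. They are the homomorphisms to the group $\mathcal G_3$ of
\cite{CHT} with multiplier $\delta$. In characteristic $\ne2$, an absolutely
irreducible conjugate self-dual $r$ of dimension 3 extends to such a
homomorphism. Indeed the matrix intertwining $r^c$ and $r^\vee$ is symmetric or
alternating, and an invertible matrix of size 3 is not alternating. We use the
same letter for $r$ and its extension.

\section{Lifts of 3-dimensional conjugate self-dual representations}

Let $q$ be an odd prime and fix $\iota:\Qb_q\cong\C$. Let $\cO$ be the ring of
integers in a sufficiently large finite extension of $\Q_q$, with uniformiser
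$\varpi$ and residue field $\F$. A $q$-adic representation of the Galois group
of a CM field is \emph{automorphic} if, up to twist by an algebraic character,
it is attached to a regular algebraic conjugate self-dual cuspidal automorphic
representation.

We say that $\rb:G_K\to\GL_3(\Fb_q)$ is \emph{large} if its image has a normal
subgroup $H$ conjugate to $\SL_3(\kappa)$, $\mathrm{SU}_3(\kappa)$ or
$\Omega_3(\kappa)\cong\mathrm{PSL}_2(\kappa)$, where $\kappa$ is a finite field
of characteristic $q$ with $|\kappa|>C$. Here $C$ is an absolute constant,
chosen in the proof of Lemma \ref{adequate}. The quotient of the image by $H$
is then abelian of order prime to $q$. By the classification of Mitchell and
Bloom \cite{Bl}, the image of an irreducible $\rb$ which is not large has an
abelian subgroup of index bounded by an absolute constant.

We call $\rho_q:G_{\Q_q}\to\U(\Zb_q)$ \emph{admissible} if its restriction to
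$G_{K_w}$, $w\mid q$, is crystalline, has distinct Hodge--Tate weights for each
embedding, and is potentially diagonalisable in the sense of
\cite[\S1.4]{BLGGT}. The last condition holds if $\rho_q$ is triangular on an
open subgroup \cite[Lemma 1.4.3]{BLGGT}.

\begin{theorem}\label{lift}
Let $\rb:G_\Q\to\U(\Fb_q)$ be large on $G_K$ and unramified outside a finite
set of primes $\Sigma\supset\{2,q\}$. Let $\rho_q$ be an admissible lift of
$\rb|_{G_{\Q_q}}$. Then $\rb$ has a lift $r:G_\Q\to\U(\Zb_q)$ such that

(i) $r$ is unramified outside $\Sigma$, and is crystalline above $q$ with the
Hodge--Tate weights of $\rho_q$;

(ii) $r|_{G_{KF_0}}$ is automorphic for some totally real Galois extension
$F_0/\Q$.
\end{theorem}

\begin{prop}\label{local}
There is a constant $h(q)$ such that every $\rhob:G_{\Q_q}\to\U(\Fb_q)$ has an
admissible lift with Hodge--Tate weights in $[-h(q),h(q)]$.
\end{prop}

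For $q\geq11$, Theorem \ref{lift} follows from \cite{BLGGT} and \cite{BG}. We
go through their argument, with the changes that allow every odd $q$.

\subsection{Proof of Theorem \ref{lift}}

A finite subgroup $G\subset\GL(V)$, with $V$ over $\Fb_q$, is \emph{adequate}
if its semisimple elements span $\End V$ and
$H^1(G,\Fb_q)=H^1(G,\End V/\Fb_q)=0$. By a \emph{component} we mean an
irreducible component of the generic fibre of a local framed deformation ring,
with the crystalline condition imposed above $q$. We enlarge $\cO$ so that the
components we use are geometrically irreducible.

We quote two results. Let $F$ be an imaginary CM field with $\zeta_q\notin F$.
Let $T$ be a finite set of finite places of $F^+$, split in $F$ and containing
those above $q$, and identify each with a chosen place $w$ of $F$ above it. Let
$b$ be an automorphic representation of $G_F$, unramified outside $T$, with
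$\bar b(G_{F(\zeta_q)})$ adequate. Consider polarised lifts of $\bar b$ which
are unramified outside $T$ and have the multiplier of $b$.
\begin{itemize}
\item[(A)] Suppose $b$ comes from an $\iota$-ordinary automorphic
representation. Choose a component at each $w\in T$, ordinary of regular weight
if $w\mid q$. Then some automorphic lift lies on the chosen components
(\cite[Theorems 9.1, 10.2]{Th1} and \cite[Proposition 1.5.1]{BLGGT}).
\item[(B)] Suppose $b$ has level prime to $q$. Then $b$ lies on a unique
component at each $w\in T$ \cite[\S\S1.3, 1.4]{BLGGT}. The global deformation
ring defined by these components is finite over $\cO$, and its $\Zb_q$-points
are automorphic \cite[Theorems 7.1, 10.1]{Th1}.
\end{itemize}
In \cite{Th1} adequacy includes the condition $q\nmid\dim b$. It serves only to
produce Taylor--Wiles primes, and \cite[Proposition 7.2, Corollary 7.3]{Th2}
replaces it by the definition above. We need this refinement only for $q=3$. We
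also use solvable base change and descent \cite[Lemma 2.2.2]{BLGGT}.

\medskip\noindent{\it Step 1: the deformation ring.}
For $v\in\Sigma$, $v\ne q$, the restriction $\rb|_{G_{\Q_v}}$ lifts to
$\U(\Zb_q)$, because moduli spaces of local Langlands parameters are flat over
$\Z[1/v]$ \cite{DHKM}. Choose a component $C_v$ of its lifts. Let $C_q$ be the
component containing $\rho_q$, and for $v\notin\Sigma$ let $C_v$ consist of the
unramified lifts. Let $R$ be the ring of deformations of $\rb$ lying on all the
$C_v$. The weights are regular, $\rb$ is odd as a $\mathcal G_3$-valued
representation, and $H^0(G_\Q,\ad\,\rb(1))=0$. Under these conditions
$\dim R\geq1$, by \cite[Theorem B, \S\S4.2, 5.1]{BG}. So it suffices to prove
that $R$ is finite over $\cO$ and that its $\Zb_q$-points satisfy (ii).

\medskip\noindent{\it Step 2: an automorphic representation of dimension 6.}
Let $\psi_0$ be a $q$-adic character of $G_K$ attached to the curve
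$y^2=x^3-x$, so that $\psi_0\psi_0^c=\epsilon$. Put
$\psi=\psi_0^m(\psi_0^c)^{-5-m}\chi/\chi^c$. We take $\chi$ of finite order and
unramified above $q$, such that $\bar\psi^2$ is ramified above some prime
$t\notin\Sigma$ split in $K$. For a local or global lift $\rho$ of $\rb$ put
\[ a(\rho)=\Ind_K^\Q(\rho\otimes\psi). \]
This is the construction $I$ of \cite[\S1.1]{BLGGT}; it takes values in
$\mathrm{GSp}_6$, with multiplier $\epsilon^{-5}$. We take $m$ so large that
$a(\rho_q)$ has distinct Hodge--Tate weights. Write $\bar a=a(\rb)$. Let
$L_0/\Q$ be a finite Galois extension containing $K(\zeta_q)$ over which $\rb$
and $\bar\psi$ are trivial.

By \cite[Theorem 3.1.2]{BLGGT}, for $q$ odd any representation
$G_\Q\to\mathrm{GSp}_6(\Fb_q)$ with multiplier $\omega^{-5}$ comes from an
$\iota$-ordinary regular algebraic self-dual cuspidal representation over some
totally real Galois field $F_0$, which may be taken linearly disjoint from
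$L_0$. Apply this to $\bar a$. Let $F$ be the compositum of $F_0$ with an
imaginary quadratic field not contained in $F_0L_0$.

To \emph{enlarge} $F$ will mean to compose it with a solvable totally real
extension of $F^+$, linearly disjoint from the splitting fields of all residual
representations introduced so far. Finitely many completions of this extension
can be prescribed \cite[Lemma 4.1.2]{CHT}. Let $T$ contain the places above
$\Sigma$ and those where $\psi$ or the automorphic representation is ramified.
After enlarging $F$, the places of $T$ split in $F$, and for $w\mid q$ both
$\bar a$ and $\omega$ are trivial on $G_{F_w}$. We may also assume that
$a(\rho_q)|_{G_{F_w}}$ lies on the same component as a sum of crystalline
characters $\bigoplus_{i=1}^6\beta_{w,i}$.

For $w\in T$ above $v\neq q$, the image of $C_v$ under
$\rho\mapsto a(\rho)|_{G_{F_w}}$ is irreducible. Choose a component $D_w$
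containing it. Let $\alpha_i=\epsilon^{iB}$, $1\le i\le6$, where $B$ exceeds
all differences of Hodge--Tate weights of $a(\rho_q)$. By Lemma \ref{adequate}
below and (A), there is an automorphic lift $a'$ of $\bar a|_{G_F}$ which lies
on $D_w$ for $w\nmid q$, and on the component of $\bigoplus\alpha_i$ for
$w\mid q$.

\medskip\noindent{\it Step 3: the tensor product.}
Let $M$ be the compositum of $F$ with a real quadratic field and a non-Galois
totally real cubic field, in both of which $q$ splits completely. We choose
them so that the Galois closure $\widetilde M/F$ has group $S_3\times\Z/2$ and
is linearly disjoint from $FL_0$. Let $F_2/F$ be the quadratic resolvent of the
cubic extension. Then $\widetilde M/F_2$ is cyclic of degree 6.

For $w\in T$ above $q$, let $w_1,\dots,w_6$ be the places of $M$ above $w$.
Choose algebraic characters $\theta_1,\theta_2$ of $G_M$ with
$\theta_1\theta_1^c=\theta_2\theta_2^c=\epsilon^{-5}$, whose Hodge--Tate
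weights at $w_i$ are those of $\alpha_i$ and of $\beta_{w,i}$ respectively
\cite[Lemma A.2.5]{BLGGT}. Multiplying $\theta_1$ by a finite order character
$\chi'/\chi'^c$, we arrange that $\bar\theta_1$ is ramified at exactly one
place above some place $u$ of $F$, which lies outside $T$ and splits completely
in $\widetilde MK$. Multiplying $\theta_2$ by the Teichm\"uller lift of
$\bar\theta_1/\bar\theta_2$, we arrange that $\bar\theta_1=\bar\theta_2$. Put
$s_i=\Ind_M^F\theta_i$, with common reduction $\bar s$.

\begin{lemma}\label{adequate}
The images of $G_{F(\zeta_q)}$ under $\bar a$ and under $\bar a\otimes\bar s$
are adequate. Moreover $\bar a\otimes\bar s$ is irreducible on $G_{F_2}$.
\end{lemma}

\begin{proof}
Let $V$ be either representation and $G$ the image. In the case of $\bar a$
read $\widetilde M=F$; this case uses only that $F$ is linearly disjoint from
$L_0$. We have $V=\bigoplus_{i\in\Omega}V_i$ with $\dim V_i=3$, and $G$
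permutes the $V_i$ through $Q=\mathrm{Gal}(\widetilde MK/F)$. This is $\Z/2$
acting on 2 points, or $\Z/2\times S_3\times\Z/2$ acting on $2\times3\times2$
points. In suitable bases, if $\rb(\gamma)$ is $X$ or $Xj$, then each non-zero
block of $\gamma$ is a scalar multiple of $X$ or of ${}^tX^{-1}$.

Let $G_0$ be the kernel of $G\to Q$. Its commutator subgroup is identified with
$H$, and has index prime to $q$. Let $A\subset G_0$ consist of the elements
which are scalar on each $V_i$. It is normal in $G$ and of order prime to $q$.
It acts on the $V_i$ by distinct characters. Indeed, the inertia group at $u$
and its conjugates separate the six lines of $\bar s$. Also
$\bar a(G_{\widetilde M(\zeta_q)})=\bar a(G_{\Q(\zeta_q)})$ contains the image
of inertia at $t$, which acts by distinct characters on the two summands of
$\bar a$. As $G_{F_2}$ is transitive on $\Omega$, the last assertion follows.

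For $C$ large, $H$ is perfect, $H^2(H,\Fb_q)=0$ by \cite{St}, and
$H^1(H,\End V_i)=0$ by \cite[Theorem 1.3]{GHT1} if $q\geq5$ and by
\cite[Theorem 1.7]{GHT2} if $q=3$. Inflation and restriction give
$H^n(G,\Fb_q)=H^n(Q,\Fb_q)$ for $n=1,2$. These groups vanish, also for $q=3$,
since $H^n(S_3,\F_3)=0$ for $n=1,2$. Similarly
\[ H^1(G,\End V)=H^1\Big(G/A,\bigoplus_i\End V_i\Big)=H^1(Q,\Fb_q[\Omega])=0,\]
as the stabilisers in $Q$ have order at most 2. It follows that
$H^1(G,\End V/\Fb_q)=0$.

It remains to see that the semisimple elements span. If $g\in G$ is semisimple,
then $A\langle g\rangle$ has order prime to $q$. So the span is stable under
multiplication by $A$ on both sides, and hence contains each block of each
semisimple element. Given $i,i'\in\Omega$, some $\gamma$ takes $i$ to $i'$ and
has order at most 2 in $Q$. (This is where $M/F$ has to be non-normal.) We show
that the $(i',i)$ blocks of the semisimple elements of $H\gamma$ span
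$\mathrm{Hom}(V_i,V_{i'})$.

Write $\rb(\gamma)=X$ or $Xj$. Let $\mathbf H\supset H$ be $\SL_3$, or $\SO_3$
if $H=\Omega_3(\kappa)$. The element $h\gamma$ is semisimple if the matrix
$(h\rb(\gamma))^2$ has distinct eigenvalues. This is a non-empty open condition
on $h\in\mathbf H$:
\begin{itemize}
\item If $\mathbf H=\SL_3$, then $hX$ is arbitrary up to scalars. Note that
$(Yj)^2=\mathrm{diag}(y,1,y^{-1})$ when $Y$ is antidiagonal with entries
$y,1,1$.
\item If $\mathbf H=\SO_3$, conjugate $\rb$ so that $H$ preserves the standard
form. Then $j$ centralises $\mathbf H$. So $X$ normalises $H$ and is a scalar
multiple of an element of $\mathbf H$, and the claim is clear.
\end{itemize}
A non-zero linear form in the $(i',i)$ block does not vanish identically on
$\mathbf H$, by Burnside's theorem. So the $h$ for which the form vanishes, or
the eigenvalues are not distinct, lie in a proper subvariety of $\mathbf H$ of
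absolutely bounded degree. Such a subvariety contains
$O(|\kappa|^{\dim\mathbf H-1})$ elements of $H$, whereas
$|H|\gg|\kappa|^{\dim\mathbf H}$. This proves the lemma once $C$ is large
enough.
\end{proof}

The representation $b=a'\otimes s_2$ has distinct Hodge--Tate weights, by the
choice of $B$. Its restriction to $G_{F_2}$ is irreducible, and is induced from
the automorphic representation $a'\otimes\theta_2$ of $G_{\widetilde M}$. By
cyclic automorphic induction \cite{AC} and quadratic descent, $b$ is
automorphic.

Enlarge $F$ once more, replacing $M$, $T$ and the $D_w$ by their base changes.
We may then assume that $\theta_1,\theta_2$ are unramified away from $q$, and
crystalline with trivial reduction above $q$.

\medskip\noindent{\it Claim:} if $w\in T$ lies above $v$, then the image of
$C_v$ under $\rho\mapsto a(\rho)\otimes s_1|_{G_{F_w}}$ is contained in the
component through $b$.

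For $w\nmid q$, consider the tensor products of the points of $D_w$ with the
unramified lifts of $\bar s$. They form an irreducible family, which contains
this image and contains $b$. As $b$ lies on only one component, the claim
follows. For $w\mid q$ the components are disjoint, so it suffices to treat
$\rho_q$. Write $\sim$ for the relation of lying on the same component. It is
compatible with conjugation, sums and tensor products, and two crystalline
characters with the same weights and the same reduction are related by it
\cite[\S1.4]{BLGGT}. Hence
\[ a(\rho_q)\otimes s_1\ \sim\ \Big(\bigoplus\beta_{w,i}\Big)\otimes
\Big(\bigoplus\alpha_i\Big)\ \sim\ s_2\otimes a'\ \sim\ b. \]

\medskip\noindent{\it Step 4: conclusion.}
Let $R_b$ be the ring in (B). By the claim, $\rho\mapsto a(\rho)\otimes s_1$
defines a map $R_b\to R$. Over $R/\mathfrak m_{R_b}R$ the universal deformation
of $\rb$ is trivial on an open subgroup. This ring is topologically generated
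by traces \cite[Lemma 2.1.12]{CHT}, so it is finite, by the argument of
\cite[Lemma 2.4]{KW1}. Thus $R$ is finite over $R_b$, and hence over $\cO$.

Let $r$ be a $\Zb_q$-point of $R$. By (B), $a(r)\otimes s_1$ is automorphic,
and so is its restriction to $G_{F_2}$. This restriction is induced from
$r\otimes\psi\theta_1$ along the abelian CM extension $\widetilde MK/F_2$. By
\cite[Lemma 2.2.4]{BLGGT}, automorphy of such an induced representation implies
that of the inducing one. So $r|_{G_{\widetilde MK}}$ is automorphic, and
solvable descent to $KF_0$ gives (ii). \hfill$\Box$

\subsection{Proof of Proposition \ref{local}}

If $q$ splits in $K$, then $\rhob$ takes values in $\GL_3$, and the proposition
is a case of \cite[Theorem 6.4.4]{EG}. Suppose that $q$ is inert. Let
$L=\Q_{q^2}$, let $\sigma\in G_{\Q_q}$ lift Frobenius, and write
$\rhob(\sigma)=Xj$.

We begin with characters. Let $L_d=\Q_{q^{2d}}$, with involution $c'$, and let
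$\bar\chi$ be a mod $q$ character of $L_d^\times$ with
$\bar\chi^{c'}=\bar\chi^{-1}$. Given integers $h_\tau$, indexed by the
embeddings of $L_d$ and with $h_{\tau c'}=-h_\tau$, define $\chi$ by
$\chi(q)=\bar\chi(q)=\pm1$ and $\chi(x)=\prod\tau(x)^{h_\tau}$ for units $x$.
Then $\chi$ is crystalline and $\chi^{c'}=\chi^{-1}$. On units, $\bar\chi$ is a
power of $\bar\tau/\bar\tau c'$. So the $(h_\tau)$ for which $\chi$ lifts
$\bar\chi$ form a coset of a fixed subgroup of finite index in $\Z^d$. Only
finitely many cosets occur, so all the weights chosen below can be bounded in
terms of $q$.

The map $\Phi(W)=XW^\perp$ is an inclusion-reversing involution on the
$G_L$-stable subspaces of $\Fb_q^3$. If $W$ is irreducible, then either
$W\cap\Phi(W)=0$, or $W$ is a line contained in $\Phi(W)$.

\medskip\noindent{\it Case 1: the second possibility does not occur.}
After conjugation $\rhob$ takes values in
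$(\prod\GL_{d_i})\rtimes\{1,j\}$, with irreducible blocks. Each block is
$\Ind_{L_d}^L\bar\chi$ for some $d$ and $\bar\chi$, and
$\bar\chi^{\sigma^n}=\bar\chi^{-1}$ for some odd $n$. Irreducibility forces
$d\mid n$. So $d$ is odd and $\sigma^n$ acts on $L_d$ as $c'$. Lift each
$\bar\chi$ as above, with all the weights distinct. The lifted block $\rho'$
satisfies $\rho'^\sigma\cong\rho'^\vee$, and the intertwining matrix $Y$ can be
scaled to lift the given one. We have $(Yj)^2=\pm\rho'(\sigma^2)$, and the sign
is $+$ because it is so modulo $\varpi$. This gives the required lift.

\medskip\noindent{\it Case 2: there is a stable line $W\subset\Phi(W)$.}
After conjugation $\rhob$ takes values in the normaliser $\mathcal B$ in $\U$
of the upper triangular group. Its diagonal characters on $G_L$ are
$\bar\chi_1,\bar\chi_2,(\bar\chi_1^\sigma)^{-1}$, with
$\bar\chi_2^\sigma=\bar\chi_2^{-1}$. Lift $\bar\chi_2$ as above, with weights
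$\pm h$. Lift $\bar\chi_1$ to a crystalline character $\chi_1$ with both
weights at least $|h|+2$. Let $\mu$ be the unramified character of $G_L$ taking
Frobenius to $1+t\in R_0=\cO[[t]]$. The characters
$\chi_1\mu,\chi_2,(\chi_1^\sigma\mu)^{-1}$ give a lift over $R_0$ of $\rhob$
modulo the unipotent radical $U$ of $\mathcal B$. The weights decrease along
the diagonal by at least 2 at each step. Hence every upper triangular
representation whose diagonal is a $\Zb_q$-specialisation of this one is
crystalline. It suffices to find one such lift of $\rhob$ to $\mathcal B$.

Let $Z$ be the centre of $U$. The $G_{\Q_q}$-modules $M_1=U/Z$ and $M_2=Z$
satisfy
\[ M_1=\Ind_L^{\Q_q}(\chi_1\mu/\chi_2),\qquad
M_2|_{G_L}=(\chi_1/\chi_2)(\chi_1/\chi_2)^\sigma\mu^2 .\]
Let $R_1$ be the $R_0$-algebra classifying further lifts to $\mathcal B/Z$, and
$R_2$ the $R_1$-algebra classifying lifts to $\mathcal B$. By obstruction
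theory, $R_i$ is a power series ring over $R_{i-1}$ modulo
$e_i=\dim H^2(\Q_q,\overline M_i)$ relations. By local duality $e_i\leq1$. If
$e_1=1$, then $\bar\chi_1/\bar\chi_2=\omega$, so that
$\overline M_2|_{G_L}=\omega^2\neq\omega$ and $e_2=0$. So there is at most one
relation $f$ in all. We show that it is non-zero modulo $\varpi$. Then $R_2$ is
flat over $\cO$ and has a $\Zb_q$-point, as required.

Suppose that $e_i=1$ and $\varpi\mid f$. The ring $R_{i-1}$ is a power series
ring over $R_0$, so we may specialise it to $\F[[t]]$. The $i$th lifting
problem becomes formally smooth over $\F[[t]]$. In particular it has a
solution, and the other solutions differ from this one by 1-cocycles. Apply
smoothness to $\F[[t]][\eta]/(\eta^2)\to\F[[t]][\eta]/(\eta^2,t\eta)$. We find
that every cocycle with values in $\overline M_i$ lifts to
$M_i\otimes\F[[t]]$. So $t$ acts injectively on
$H^2(\Q_q,M_i\otimes\F[[t]])$. This module is finitely generated, and it is
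torsion by duality, since $\mu$ has infinite order. It is therefore zero, and
so is its quotient $H^2(\Q_q,\overline M_i)$. This contradicts $e_i=1$.
\hfill$\Box$

\section{Compatible systems and their rigidity}

Let $\iota$ now run through all isomorphisms $\Qb_\ell\cong\C$, for all primes
$\ell$. If $\pi$ is a regular algebraic conjugate self-dual cuspidal
representation of $\GL_3$ over a CM field, we twist its Galois representations
$r_\iota(\pi)$ so that they are conjugate self-dual. They are irreducible
\cite{BR}. They are de Rham, and satisfy local-global compatibility at all
finite places \cite{Car}.

By a \emph{system} we mean a family $(r_\iota)$ of strongly irreducible,
conjugate self-dual representations $G_K\to\GL_3(\Qb_\ell)$, up to isomorphism,
such that:

-- for some totally real Galois field $F_0$ and some $\pi$ as above over
$KF_0$, we have $r_\iota|_{G_{KF_0}}\cong r_\iota(\pi)$ for all $\iota$;

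-- for every finite place $v$ of $K$, the Frobenius-semisimple Weil--Deligne
representation $\mathrm{WD}_v$ over $\C$ attached to $r_\iota|_{G_{K_v}}$ is
independent of $\iota$.

A system is determined by any one of its members. Its Frobenius eigenvalues are
algebraic numbers, and its set of Hodge--Tate weights is independent of
$\iota$.

The \emph{depth} of a representation of a local Galois or Weil group is the
infimum of the $u\geq0$ such that the upper ramification group of index $u$
acts trivially. Let $S$ be a finite set of primes. A system is
\emph{$(S,D,h)$-bounded} if $\mathrm{WD}_v$ is unramified, with trivial
monodromy, outside $S$, has depth at most $D$ above $S$, and the weights lie in
$[-h,h]$. A mod $q$ representation is \emph{$(S,D)$-bounded} if it is
unramified outside $S\cup\{q\}$ and has depth at most $D$ above
$S\setminus\{q\}$.

\begin{prop}\label{system}
The restriction to $G_K$ of the lift $r$ in Theorem \ref{lift} is a member of a
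system. Suppose that $S=\Sigma\setminus\{q\}$, that $\rb|_{G_K}$ is
$(S,D)$-bounded, and that $\rho_q$ has weights in $[-h,h]$. Then this system is
$(S,D,h)$-bounded.
\end{prop}

\begin{proof}
An irreducible 3-dimensional representation with distinct Hodge--Tate weights
is either strongly irreducible or induced from a character of a cubic
extension. As $\rb$ is large, $r$ is strongly irreducible.

We follow the argument of Taylor and Dieulefait \cite{D}. Put $F=KF_0$. For
$K\subset F'\subset F$ with $F/F'$ solvable, $r|_{G_{F'}}$ comes from some
$\pi_{F'}$. By Brauer's theorem, write $1=\sum n_i\Ind_{F_i}^K\chi_i$ with
$F/F_i$ solvable and $\chi_i$ a character of $\mathrm{Gal}(F/F_i)$. Define the
virtual representation
\[ r_\iota=\sum n_i\,\Ind_{F_i}^K\big(r_\iota(\pi_{F_i})\otimes
\iota^{-1}\chi_i\big). \]
Mackey's formula expresses its norm in terms of homomorphisms between
representations which are irreducible on $G_F$. Whether two of these are
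isomorphic is read off from Frobenius traces, so the norm is independent of
$\iota$. It is therefore 1, and $r_\iota$ is irreducible of dimension 3, with
the same Frobenius polynomials as $r$. In particular it is conjugate self-dual
and restricts to $r_\iota(\pi_{F'})$. Taking for $F'$ a decomposition field of
$v$ gives the compatibility at $v$.

By strong irreducibility, the trace does not vanish identically on any
connected component of the Zariski closure of $r(G_K)$. So the places with
Frobenius trace zero have density zero, and no $r_\iota$ is induced. Thus we
have a system. It is unramified above $q$ because $r$ is crystalline. At the
other places $r$ and $\rb$ have the same depth, because the kernel of reduction
is a pro-$q$ group.
\end{proof}

The next proposition takes the place of a modularity lifting theorem. It allows
$q=2$ and any residual representation.

\begin{prop}\label{rigid}
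Fix $S,D,h$, a prime $q\in S$, an isomorphism $\iota:\Qb_q\cong\C$, and a
semisimple $\rb:G_K\to\GL_3(\Fb_q)$. Only finitely many $(S,D,h)$-bounded
systems have $\rb$ as the semisimplified reduction of $r_\iota$.
\end{prop}

\begin{proof}
There are finitely many inertial types of dimension 3 and depth at most $D$ at
each place. Indeed, an irreducible representation of the Weil group has finite
image up to unramified twist. By Jordan's theorem it becomes a sum of
characters over one of finitely many extensions, and these characters have
bounded conductor.

Suppose that the proposition fails. We may assume that infinitely many of the
$r_\iota$ have the same inertial types and labelled weights above $q$. Each can
be conjugated into $\GL_3(\Zb_q)$ with reduction equal to $\rb$: make the
reduction block triangular, then conjugate by a diagonal matrix whose entries
have small valuation. We get infinitely many $\Zb_q$-points, with distinct
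traces, of the Noetherian ring $R^\square$ of framed deformations of $\rb$
unramified outside $S$. Passing to an infinite subset, we may assume that their
Zariski closure in $\mathrm{Spec}\,R^\square[1/q]$ is $\mathrm{Spec}\,A$, with
$A$ a domain. Let $r_A$ be the resulting representation over $A$.

The algebraic closure of $\Q_q$ in $A$ embeds in a residue field of $A$, so it
is finite over $\Q_q$. It cannot contain all the traces of $r_A$, because our
points have distinct traces. So some $f=\mathrm{tr}\,r_A(g)$ is transcendental.
The completion of $A$ at a regular closed point is a power series ring
containing $A$, in which $f$ is not constant. Hence $df$ is not torsion in the
finite $A$-module of continuous differentials. It is therefore non-zero in the
cotangent space at every closed point of some dense open set, and in particular
at one of our points $r=r_\iota$. We obtain a map $A\to E[\eta]/(\eta^2)$, with
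$E/\Q_q$ finite, which gives a non-trivial deformation $r_\eta$ of $r$.

By \cite[Theorem 2.7.6]{Ki1}, there is a quotient of $R^\square[1/q]$ whose
points with values in finite $\Q_q$-algebras are exactly those that are
potentially semistable above $q$, of the given types and weights. As $A$ is
reduced, it is a quotient of this ring. So $r_\eta$ is de Rham. Also
$\mathrm{tr}\,r_A(cgc)=\mathrm{tr}\,r_A(g^{-1})$ for all $g$, since this holds
at a dense set of points. As $r$ is absolutely irreducible,
$r_\eta^c\cong r_\eta^\vee$, and $r_\eta$ extends to $\U(E[\eta]/(\eta^2))$.
This gives a non-zero class in $H^1(\Q,\ad\,r)$ which is de Rham at $q$. Its
restriction to $F_0$ is still non-zero.

The local components of $\pi$ are generic, so this restriction lies in
$H^1_f(F_0,\ad\,r)$ (see \cite[\S1]{NT}). But $H^1_f(F_0,\ad\,r_\iota(\pi))$
vanishes, for every $q$, if the image of $G_{KF_0(\zeta_{q^\infty})}$ is
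enormous \cite[Theorem A]{NT}, and indeed if it is irreducible \cite{Th3}. By
strong irreducibility the Zariski closure of this image contains $\SL_3$ or
$\SO_3$, so these conditions hold. This is a contradiction.
\end{proof}

\section{Mod 2 representations unramified outside 2}

\begin{theorem}\label{base}
There are finitely many semisimple representations $\rb:G_K\to\GL_3(\Fb_2)$
unramified outside 2.
\end{theorem}

\begin{proof}
Let $E/K$ be the field cut out by $\rb$, let $L=\Q_2(i)$, and let $G^u$ be the
image of the ramification group $G_L^u$. We claim that
\begin{equation}\label{int}
\int_0^\infty\big(1-|G^u|^{-1}\big)\,du\ \leq\ 23/4 .
\end{equation}
Grant this. The valuation of the different of $E/K$, normalised by
$v(1+i)=1$, is the same integral taken from $-1$. So it is at most $27/4$. The
root discriminant of $K$ is 2, so that of $E$ is at most
\[ 2\cdot2^{27/8}=2^{35/8}<20.8 .\]
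As the degree of a number field tends to infinity, the lower limit of its root
discriminant is at least $4\pi e^\gamma>22.3$, unconditionally \cite{O}. So
$[E:\Q]$ is bounded, and the theorem follows from Hermite's theorem.

To prove (\ref{int}), recall that a quadratic character of a 2-adic field of
absolute ramification index $e$ has depth at most $2e$. If its Kummer class has
even valuation, the depth is at most $2e-1$.

Suppose that $\rb|_{G_L}$ has at most two Jordan--H\"older factors. They become
trivial over a tame extension, and over it the image is abelian of exponent at
most 2. As $L$ has $e=2$, we get $G^u=1$ for $u>4$.

Otherwise the factors are three characters. They have odd order and the residue
field of $L$ is $\F_2$, so they are unramified. Over an unramified extension
$L'$ of $L$ we thus have
\[ \rb=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad dz=x\cup y, \]
where $x,y:G_{L'}\to\Fb_2$ are homomorphisms. Write them as linear combinations
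of characters $x_0,\dots,x_m$ with values in $\F_2$. We can choose these so
that $x_1,\dots,x_m$ have Kummer classes of even valuation, and hence depth at
most 3. Then $x\cup y=\sum c_{ij}\,x_i\cup x_j$ as cochains. After a further
unramified extension the classes of the $x_i\cup x_j$ vanish, so that
$x_i\cup x_j=dz_{ij}$ with $z_{ij}$ valued in $\F_2$. Now
$z-\sum c_{ij}z_{ij}$ is a homomorphism. Therefore on $G_L^u$, for $u>4$, we
have $x=y=0$ and $z=\sum c_{ij}z_{ij}$.

The cochain $z_{ij}$ is a homomorphism on $\ker x_i$, and also on $\ker x_j$.
Let $x_*$ be either of $x_i,x_j$. If $x_*$ is unramified, then $z_{ij}$
vanishes on $G_L^u$ for $u>4$. Otherwise $x_*$ cuts out a field $L''$ with
$e=4$. If $b$ is the depth of $x_*$, then $G_L^u=G_{L''}^{2u-b}$ for $u>b$. So
$z_{ij}$ vanishes on $G_L^u$ for $u>4+b/2$. For $(i,j)\neq(0,0)$ we can take
$b\leq3$, and in any case $b\leq4$. Hence $|G^u|\leq2$ for $u>11/2$, and
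$G^u=1$ for $u>6$. The integral is at most $11/2+1/4=23/4$.
\end{proof}

\section{Finiteness, via induction on the ramified primes}

\begin{theorem}\label{fin}
Let $S$ be a finite set of primes containing 2.

(i) For all $D$ and $h$, there are finitely many $(S,D,h)$-bounded systems.

(ii) For all $D$ and every prime $q\notin S$, there are finitely many
semisimple, conjugate self-dual, $(S,D)$-bounded representations
$G_K\to\GL_3(\Fb_q)$.
\end{theorem}

We first record a standard lemma.

\begin{lemma}\label{abelian}
Fix a number field, a dimension, $q$, $S$, $D$ and $B$. There are finitely many
semisimple $(S,D)$-bounded mod $q$ representations whose image has an abelian
subgroup of index at most $B$.
\end{lemma}

\begin{proof}
The image has a normal abelian subgroup of index at most $B!$. By Hermite's
theorem its fixed field lies in a finite set. Over this field the
representation is a sum of characters, by Clifford's theorem. These are tame
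above $q$ and of bounded depth elsewhere, so they factor through a fixed ray
class group. Hence only finitely many splitting fields occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}]
For $S=\{2\}$, part (i) follows from Theorem \ref{base} and Proposition
\ref{rigid} with $q=2$. In the same way, (ii) for $S$ and $q$ implies (i) for
$S\cup\{q\}$, by Proposition \ref{rigid}. By induction on $|S|$, it remains to
deduce (ii) for $S$ from (i) for $S$.

Let $\rb$ be as in (ii), and note that $q$ is odd. Suppose that $\rb$ is large.
By Proposition \ref{local}, Theorem \ref{lift} and Proposition \ref{system}, it
is the reduction of the member $r_\iota$ of an $(S,D,h(q))$-bounded system,
where $\iota$ is fixed. The prime $q$ is no longer ramified in this system. So
by (i) there are finitely many large $\rb$.

We show that Lemma \ref{abelian} applies to all the others, with one value of
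$B$. This is clear if $\rb$ is irreducible and not large, or is a sum of
characters. In the remaining case $\rb=\bar\sigma\oplus\bar\chi$, with
$\bar\sigma$ irreducible of dimension 2 and conjugate self-dual. Then
$\ad^0\bar\sigma$ is conjugate self-dual and $(S,D)$-bounded. If it is large,
it lies in the finite set just found, so the projective image of $\bar\sigma$
has bounded order. If not, Dickson's classification shows that this projective
image is dihedral or of bounded order. In each case the image of $\rb$ has an
abelian subgroup of bounded index.
\end{proof}

\section{Even representations}

Fix $N$, and let $S$ be the set of primes dividing $2N$. There is a $D$ such
that, for every $p$ and every $\rhob:G_\Q\to\GL_2(\Fb_p)$ with
$N(\rhob)\mid N$, both $\rhob$ and $\ad^0\rhob|_{G_K}$ are $(S,D)$-bounded. For
$p$ odd we choose an orthonormal basis of $\ad^0\rhob$, so that it takes values
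in $\SO_3$. This group commutes with $j$. Multiplying $\ad^0\rhob(g)$ by $j$
when $g\notin G_K$ therefore extends $\ad^0\rhob|_{G_K}$ to a homomorphism
$G_\Q\to\U(\Fb_p)$. The same construction applies to local lifts of $\rhob$.

\begin{prop}\label{fixedp}
For each $p$ there are finitely many semisimple $\rhob:G_\Q\to\GL_2(\Fb_p)$
with $N(\rhob)\mid N$.
\end{prop}

\begin{proof}
For $p=2$ this follows from Serre's conjecture and class field theory. Let $p$
be odd. If $\ad^0\rhob|_{G_K}$ is large, it lies in a finite set, by Theorem
\ref{fin}(ii) for $S\setminus\{p\}$. If not, we use Dickson's classification.
In both cases the image of $\rhob$ has an abelian subgroup of bounded index,
and Lemma \ref{abelian} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{fixedp} it suffices to bound $p$. Suppose that for
infinitely many $p>\max(C,5k)$ we are given an even irreducible $\rhob_p$ of
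level dividing $N$ and weight $k$. By the definition of the weight, the
characters of inertia at $p$ are either $\omega^{k-1}$ and $1$, or
$\omega_2^{k-1}$ and $\omega_2^{p(k-1)}$, where $\omega_2$ is fundamental of
level 2. Their ratio has order at least $(p-1)/(k-1)>5$. By Dickson's
classification, the projective image of $\rhob_p$ is dihedral or contains
$\mathrm{PSL}_2(\F_p)$.

\medskip\noindent{\it The dihedral case.}
Here the projective image of inertia at $p$ is cyclic of order greater than 2.
So $\rhob_p=\Ind_F^\Q\bar\chi$ with $F$ quadratic and unramified at $p$, hence
unramified outside $N$. The field $F$ is real, since $\rhob_p(c)$ is scalar.
For each of these finitely many fields fix a totally positive unit $x\ne1$ with
$x\equiv1\bmod N$. The conductor of $\bar\chi$ divides $Np$. If $p$ splits in
$F$, then $\bar\chi$ is $\omega^{k-1}$ on inertia at one place
$\mathfrak p\mid p$ and is unramified at the other. If $p$ is inert, it is
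$\omega_2^{k-1}$ or its conjugate on inertia at $\mathfrak p=(p)$. Artin
reciprocity gives $x^{k-1}\equiv1\bmod\mathfrak p$. So $p$ divides the non-zero
integer $N_{F/\Q}(x^{k-1}-1)$, and only finitely many $p$ occur.

\medskip\noindent{\it The remaining case.}
We may now assume that every $\ad^0\rhob_p|_{G_K}$ is large. The restriction of
$\rhob_p$ to $G_{\Q_p}$ has a crystalline lift with weights $0,k-1$, which is
triangular or induced from $\Q_{p^2}$. Its adjoint gives an admissible lift
with weights $0,\pm(k-1)$. Choose $\iota_p:\Qb_p\cong\C$. By Theorem \ref{lift}
and Proposition \ref{system}, $\ad^0\rhob_p|_{G_K}$ is the reduction of the
member at $\iota_p$ of an $(S,D,k-1)$-bounded system. These bounds do not
depend on $p$. By Theorem \ref{fin}(i), one system $(r_\iota)$ serves for
infinitely many $p$.

For $v$ outside $S$, let $a_v$ and $d_v$ be the trace and determinant of
Frobenius in this system. The representation $\ad^0\rhob_p|_{G_K}$ extends to
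$G_\Q$ and has trivial determinant. So the algebraic numbers $a_v-a_{cv}$ and
$d_v-1$ vanish modulo primes of infinitely many residue characteristics, and
are therefore zero.

Fix one of these $p$ and put $r=r_{\iota_p}$. We have shown that
$r^c\cong r$ and $\det r=1$. So $r$ has exactly two extensions to a
3-dimensional representation of $G_\Q$. They differ by $\delta$, and so do
their determinants. Let $\tilde r$ be the one with trivial determinant. Since
$r^\vee\cong r^c\cong r$, its dual is another such extension, so $\tilde r$ is
self-dual. The same uniqueness modulo $p$ shows that $\tilde r$ reduces to
$\ad^0\rhob_p$. As $\rhob_p$ is even, the involution $\tilde r(c)$ reduces to
the identity, and as $p$ is odd it is the identity. Thus
$\mathrm{tr}\,\tilde r(c)=3$.

On the other hand, by quadratic descent from $KF_0$, the representation
$\tilde r|_{G_{F_0}}$ is attached to a regular algebraic, essentially self-dual
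cuspidal representation of $\GL_3$ over the totally real field $F_0$. For an
irreducible representation of odd dimension arising in this way, complex
conjugation has trace $\pm1$ \cite{Tay}. This contradiction proves the theorem.
\end{proof}

\noindent{\bf Remark:} In Serre's convention a representation unramified at an
odd prime $p$ has weight $p$. If one gives it weight 1 instead, then Theorem
\ref{main} fails for $k=1$, as is noted in \cite{CV}: an even irreducible Artin
representation stays irreducible modulo almost every prime. In our proof the
condition $k\geq2$ is what makes the weights $0,\pm(k-1)$ distinct.

\end{document}
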